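\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\price}{price}
\DeclareMathOperator{\Ball}{Ball}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\title{Correlation clustering has a PTAS in minor-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time approximation scheme (PTAS) for minimizing disagreements in correlation clustering on $K_h$-minor-free graphs with arbitrary edge weights. The algorithm is deterministic and runs in time
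\[ n^{O_h(1/\epsilon)}. \]
A PTAS was known for planar graphs, due to Klein, Mathieu and Zhou~\cite{KMZ15}, whereas the best ratio for $K_h$-minor-free graphs was $O(\log h)$. Our result also gives a PTAS for multicut, with any number of demand pairs, whenever the supply and demand edges together exclude a fixed minor. The proof uses neither planar duality nor the graph minor structure theorem. Its main ingredient is a balanced separator across which demands, as well as edges, can be cheaply rerouted through a few portals.
\end{abstract}

\section{Introduction}

Correlation clustering was proposed by Bansal, Blum and Chawla~\cite{BBC04} for grouping objects from pairwise evidence, without fixing the number of groups. The input is a graph in which every edge has a non-negative weight and a sign.\footnote{Appendix~\ref{app:notation} collects our terminology.} A partition of the vertices into groups \emph{disagrees} with a positive edge that joins two groups, and with a negative edge that lies within one group. The goal is to minimize the total weight of the disagreements.

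In general graphs the problem has an $O(\log n)$-approximation~\cite{CGW05,DEFI06}, and the Unique Games Conjecture rules out a constant ratio~\cite{CKKRS06}. Demaine, Emanuel, Fiat and Immorlica~\cite{DEFI06} obtained the ratio $O(h^3)$ for $K_h$-minor-free graphs. With the padded decompositions of Conroy and Filtser~\cite{CF25}, their rounding approach gives $O(\log h)$. The problem is NP-hard in planar graphs~\cite{BKKZ13}, where Klein, Mathieu and Zhou~\cite{KMZ15} found a PTAS by passing to a connectivity problem in the dual graph. To our knowledge, the existence of a PTAS has remained open even for graphs of bounded genus and for planar graphs with one extra vertex. We settle the question for every proper minor-closed class.

\begin{theorem}\label{thm:main}
For every fixed $h$ there is a deterministic algorithm that, given $\epsilon\in(0,1)$ and an $n$-vertex $K_h$-minor-free graph with signed, weighted edges, finds a $(1+\epsilon)$-approximate correlation clustering in time $n^{O_h(1/\epsilon)}$.
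\end{theorem}

Running times omit a factor polynomial in the bit length of the weights. The algorithm builds polynomially many instances of treewidth $O_h(\epsilon^{-1}\log n)$, solves each by dynamic programming over a bounded set of labels, and keeps the best result.

\subsection{Implication: Approximating multicut}

In the \emph{multicut} problem we are given an edge-weighted \emph{supply graph} $G=(V,E)$ and a set $D$ of vertex pairs, called \emph{demands}. We must delete edges of minimum total weight so that no demand pair remains connected. This is APX-hard already when $G$ is a star~\cite{GVY97}, so a PTAS needs some restriction on $D$. Treating demands as very heavy negative edges in Theorem~\ref{thm:main} gives the following.

\begin{theorem}\label{thm:multicut}
Multicut has a deterministic $(1+\epsilon)$-approximation in time $n^{O_h(1/\epsilon)}$ when the graph $(V,E\cup D)$ is $K_h$-minor-free.
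\end{theorem}

Cohen-Addad, Colin de Verdi\`ere and de Mesmay~\cite{CCM18} gave a near-linear approximation scheme for a fixed number of terminals on a fixed surface. Our scheme is slower, but it applies to any minor-free supply graph in which a fixed number of vertices cover the demands. It also allows arbitrarily many disjoint demands. The two theorems are in fact equivalent (Appendix~\ref{app:reduction}), and we prove the second.

\subsection{Techniques}

A natural approach to cut problems is to embed the graph into graphs of small treewidth. Cohen-Addad, Le, Pilipczuk and Pilipczuk~\cite{CLPP23} embed minor-free metrics into polylogarithmic treewidth with expected distortion $1+\epsilon$. They use separators made of low-diameter clusters, with a portal for each cluster. Le~\cite{Le26} recently reached treewidth $O(\epsilon^{-1}\log n)$ for planar graphs and extended the method to minor-free graphs. The duality of R\"acke~\cite{Racke08} turns such statements about lengths into statements about cuts. We use this general scheme. When there are no demands, our Lemma~\ref{lem:main} is essentially an embedding theorem of this kind, and we claim no novelty for that case.

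Demands are the obstacle. An edge that crosses a separator can take a detour through a portal, at a cost proportional to its weight. A demand has no weight and must be satisfied exactly. We delete such a demand, and in exchange add weighted edges that pay for cutting out a cluster around one of its ends whenever the demand might be violated. This requires portals on both sides of the demand. The cost of putting a cluster into the separator therefore depends on all its neighbors, and one small cluster may be a neighbor of everything.

We refine a hierarchy of clusters until this no longer happens. Two facts keep the refinement affordable. The cost of refining along a chain of nested clusters telescopes, however many scales the chain spans. Also, a contracted cluster graph is a minor and hence sparse, so few disjoint clusters have high degree. Borradaile, Le and Wulff-Nilsen~\cite{BLW17} combined sparsity of cluster graphs with amortization over scales to bound the weight of spanners. Our initial partition follows ideas of Lee and Naor~\cite{LN05} and of Englert et al.~\cite{EGKRTT14}, and our refinement rule resembles the closure operation of Drange et al.~\cite{Drange16}.

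\subsection{Future directions}

Our scheme is not an efficient PTAS, since the exponent of $n$ grows with $1/\epsilon$. We do not know whether this can be avoided. It would also be interesting to handle the variant of multicut in which vertices are deleted.

\section{Bounding the treewidth of an instance}\label{sec:treewidth}

Fix a multicut instance $G=(V,E)$, $D$, with positive rational weights $c$, and let $\Gamma=(V,E\cup D)$. We may assume that $G$ is connected and that $n=|V|\ge2$. Let $\sigma\ge1$ be an integer such that every simple $K_h$-minor-free graph has a vertex of degree at most $\sigma$. One can take $\sigma=O(h\sqrt{\log h})$~\cite{Kostochka84,Thomason84}. From now on, $O(\cdot)$ hides factors that depend only on $h$.

A \emph{system} is a set of variables, each with a \emph{location} in $V$, together with constraints on pairs of variables. A constraint is a demand, a weighted positive edge or a weighted negative edge. A \emph{labeling} maps the variables to an arbitrary set. It is \emph{feasible} if the ends of every demand have different labels. It \emph{pays} for positive edges whose ends have different labels and for negative edges whose ends have equal labels, and its \emph{cost} is the total weight paid. The input is a system $I_0$ with variables $V$, positive edges $E$ and demands $D$. Its minimum cost is the weight $\OPT$ of an optimal multicut.

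A system $I'$ \emph{dominates} $I$ if any feasible labeling of $I'$ can be turned, in polynomial time, into a feasible labeling of $I$ of no greater cost. A \emph{surrogate} is a system that dominates $I_0$, has the vertices of $V$ among its variables (each located at itself), and has a subset of $D$ as its demands.

Suppose that the edges of $G$ are given positive lengths $x$, and let $d$ be the shortest-path metric of $G$. Distances between variables are measured between their locations. The \emph{length} of a positive edge $ab$ is $d(a,b)$. The length of a negative edge $ab$ is the minimum of $d(a,s)+d(t,b)$ over all ordered pairs $(s,t)$ with $st\in D$. The \emph{volume} of a set of edges, or of a system, is the sum of weight times length over its edges. We will prove:

\begin{lemma}\label{lem:main}
Given positive rational lengths $x$ and $\epsilon\in(0,1)$, we can compute in polynomial time a surrogate of volume at most $(1+\epsilon)\sum_{e\in E}c(e)x(e)$, and a tree decomposition of its constraint graph of width $O(\epsilon^{-1}\log n)$. The bit length of its weights has a polynomial bound that does not depend on $x$.
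\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:multicut}]
Delete an optimal multicut from $G$ and contract the resulting components in $\Gamma$. This minor has a proper coloring with $\sigma+1$ colors. So there is a coloring $\chi$ of $V$ with $\sigma+1$ colors that separates every demand, and whose set $F^*\subseteq E$ of bichromatic edges has weight at most $\OPT$.

Given a surrogate, route each of its edges along the one or two shortest paths that define its length. Let $f(e)$ be the total weight routed through $e\in E$, so that the volume is $\sum_e f(e)x(e)$. Label each variable by the color of its location. This labeling is feasible. If it pays for a positive edge, the path of that edge meets $F^*$. If it pays for a negative edge, one of the two paths meets $F^*$, because $\chi(s)\ne\chi(t)$. Its cost is therefore at most $f(F^*)$.

We choose lengths by multiplicative weights, as in~\cite{GK07,Racke08}. Start with $x_1(e)=1/c(e)$. In round $i$, apply Lemma~\ref{lem:main} to $x_i$ to get a surrogate with loads $f_i$. Let $\alpha_i$ be the largest number in $(0,1]$ with $\alpha_if_i\le c$, and set
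\[ x_{i+1}(e)=x_i(e)\left(1+\epsilon\alpha_i\frac{f_i(e)}{c(e)}\right). \]
Stop once $A=\sum_i\alpha_i$ is at least $\epsilon^{-2}\ln(2|E|)$. The sum $\sum_ec(e)x_i(e)$ starts at $|E|$ and grows by a factor of at most $1+\epsilon(1+\epsilon)\alpha_i$ in round $i$. Put $L(e)=\sum_i\alpha_if_i(e)/c(e)$. Since $(1+\epsilon)^y\le1+\epsilon y$ for $y\in[0,1]$, we get
\[ (1+\epsilon)^{L(e)}\le |E|\exp\big(\epsilon(1+\epsilon)A\big). \]
Using $\ln(1+\epsilon)\ge\epsilon/(1+\epsilon)$, this gives $L(e)\le(1+\epsilon)(1+2\epsilon)A\le(1+5\epsilon)A$. Each round increases $A$ or some $L(e)$ by $1$, so there are $O(|E|A)$ rounds. All the numbers involved have polynomial bit length.

Now $\sum_i\alpha_if_i(F^*)\le(1+5\epsilon)A\cdot\OPT$. Hence one of the surrogates has a feasible labeling with $\sigma+1$ labels and cost at most $(1+5\epsilon)\OPT$. For each surrogate, dynamic programming over the tree decomposition finds the cheapest feasible labeling with $\sigma+1$ labels. It uses $(\sigma+1)^{O(\epsilon^{-1}\log n)}=n^{O(1/\epsilon)}$ states per bag. We convert the best of these labelings to a labeling of $I_0$ and return the edges it pays for. Running the algorithm with $\epsilon/5$ proves the theorem.
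\end{proof}

\subsection{Proof overview}

We build the surrogate by divide and conquer. A \emph{region} of a system is a pair $(U,B)$ of disjoint sets of variables, with $U\subseteq V$, that has three properties. The variables of $U\cup B$ have distinct locations. Every constraint with an end in $U$ has its other end in $U\cup B$. No negative edge has an end in $U$. We write $\vol(U)$ for the volume of the positive edges that have an end in $U$.

\begin{lemma}\label{lem:split}
There is a constant $\gamma=\gamma(h)\ge1$ with the following property. Let $m\ge2$ be an integer, and let $(U,B)$ be a region of a surrogate $I$ with $U\ne\emptyset$ and $|B|\le m^2$. In polynomial time we can find a partition $V_1,\dots,V_r$ of $V$, a set $P$ of at most $\gamma m$ variables, and a surrogate $I'$ that dominates $I$. Each variable of $P$ is new or belongs to $U\cup B$. The system $I'$ arises from $I$ by deleting constraints with an end in $U$ and adding edges within $U\cup B\cup P$. Moreover:
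\begin{description}
\item[S1] For each $j$, the sets $U_j=(U\cap V_j)\setminus P$ and $B_j=(B\cap V_j)\cup P$ form a region of $I'$.
\item[S2] $|U_j|\le|U|/2$ and $|B_j|\le|B|/2+\gamma m$.
\item[S3] The volume of $I'$ exceeds that of $I$ by at most $(\gamma/m)\vol(U)$.
\end{description}
\end{lemma}

Here and below, we identify a variable of $U\cup B\cup P$ with its location. We call the members of $P$ \emph{portals}. By S2 the recursion has logarithmic depth, so by S3 it suffices to take $m=O(\epsilon^{-1}\log n)$.

The proof of Lemma~\ref{lem:split} has five phases. Phase~1 builds a hierarchy of clusters. Phases~2 and~3 select a partition of $V$ from this hierarchy. Removing any one of its members costs $O(1)$ portals and $O(\vol(U)/m^2)$ volume. Phase~4 groups the members into connected cells that are as cheap to remove, up to a constant factor, so that $O(m^2)$ cells cover all the edges between cells. Some $O(m)$ cells then form a balanced separator. Phase~5 rewrites the constraints that cross it. Although a surrogate need not be minor-free, all the clustering takes place in the fixed graph $\Gamma$, which is.

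\section{Splitting a region}\label{sec:split}

A vertex set is \emph{connected} if it induces a connected subgraph of $\Gamma$. Two sets \emph{touch} if they intersect or an edge of $\Gamma$ joins them. Diameters and closed balls refer to $d$, and $\delta(X)$ is the set of edges of $E$ with exactly one end in $X$. We use sparsity in the following form.

\begin{lemma}\label{lem:sparse}
Let each of $\cX$ and $\cY$ be a family of pairwise disjoint connected sets, with weights $\omega$ in $[0,1]$. Suppose that every member of $\cX$ is connected or empty after the union of any subfamily of $\cY$ is deleted from it. Then
\[ \sum_{X\in\cX,\ Y\in\cY,\ X\text{ touches }Y}\omega(X)\,\omega(Y)\ \le\ 5\sigma\big(\omega(\cX)+\omega(\cY)\big). \]
In particular, this holds if every member of $\cX$ that meets a member of $\cY$ is contained in it.
\end{lemma}

\begin{proof}
The pairs with $X\subseteq Y$ contribute at most $\omega(\cX)$. For any other touching pair, some edge joins $Y$ to a vertex $v\in X\setminus Y$; if $X$ meets $Y$, this is because $X$ is connected. Select each member of $\cY$ independently with probability $1/2$, and delete the selected sets from the members of $\cX$. Contract the selected sets and the nonempty remains of the members of $\cX$, and discard all other vertices. This gives a simple minor $J$ of $\Gamma$.

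With probability at least $1/4$, the set $Y$ is selected and $v$ is in no selected set. In that case $XY$ is an edge of $J$. The graph $J$ has an orientation with out-degrees at most $\sigma$. Bounding each product by the weight of the tail, the sum of the products over the edges of $J$ is at most $\sigma(\omega(\cX)+\omega(\cY))$. Taking expectations proves the lemma.
\end{proof}

Let $F$ be the set of positive edges with an end in $U$, and fix a shortest path in $G$ for each of them. Put $M=m^2$ and $\tau=2\vol(U)/M$. Define $w\colon E\to\mathbb{Q}_{\ge0}$ so that $\tau w(e)$ is the total weight of the edges of $F$ whose paths use $e$. The \emph{mass} of a vertex is
\[ \mu(v)=\sum_{e\in E:\ v\in e}w(e)x(e), \]
so $\mu(V)=M$. If $\vol(U)=0$, we take any $w$ with $\mu(V)=M$.

\subsection{Phase 1: A hierarchy of clusters}

\paragraph{Centers.} Let $r(v)$ be the least $r$ with $\mu(\Ball(v,r))>1$. Scan the vertices in non-decreasing order of $r(v)$, and make $v$ a \emph{center} if $\Ball(v,r(v))$ is disjoint from the balls of the earlier centers. The set $Z$ of centers has size at most $M$. The \emph{height} $\eta(v)=d(v,Z)$ is at most $2r(v)$, which gives:

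\begin{observation}\label{obs:mass}
A set that contains $v$ and has diameter less than $\eta(v)/2$ has mass at most $1$.
\end{observation}

\paragraph{Blocks.} For each integer $i$ we choose a threshold $\theta_i\in[2^i,2^{i+1})$. Let $E_i$ be the set of edges $uv\in E$ with $\eta(u)\le\theta_i<\eta(v)$, and choose $\theta_i$ to minimize $w(E_i)$. By averaging, $2^iw(E_i)$ is at most the sum, over all edges $uv$, of $w(uv)$ times the length of the part of $[2^i,2^{i+1})$ between $\eta(u)$ and $\eta(v)$. Since $|\eta(u)-\eta(v)|\le x(uv)$, we have $\sum_i2^iw(E_i)\le M$.

The shells $H_i=\{v:\theta_{i-1}<\eta(v)\le\theta_i\}$ partition $V\setminus Z$. We partition each nonempty shell $H_i$ into connected sets of diameter at most $2^{i-2}$, using Lemma~\ref{lem:partition} of Appendix~\ref{app:tools}. These sets are the \emph{blocks} of level $i$. By Observation~\ref{obs:mass}, each block has mass at most $1$. The edges between blocks of level $i$ have total weight $O(\mu(H_i)/2^i)$, and every edge leaving $H_i$ is in $E_{i-1}\cup E_i$. Hence
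\begin{equation}\label{eq:blocks}
\sum_i\ \sum_{X\text{ a block of level }i}2^i\,w(\delta(X))=O(M).
\end{equation}

\begin{claim}\label{clm:assign}
The blocks can be assigned to centers so that the following holds. For every center $z$ and every $i$, the union $T(z,i)$ of $\{z\}$ and the blocks of level at most $i$ assigned to $z$ is connected and has diameter $O(2^i)$.
\end{claim}

\begin{proof}
Assign each center to itself, and process the levels in increasing order. For level $i$, take the $\xi$ partitions of Theorem~\ref{thm:cover} for radius $2^{i+2}$, one after another. For each partition, apply the following rule as long as possible. If an unassigned block $X$ of level $i$ is contained in a part, and has an edge to an assigned vertex $u$ of the same part, assign $X$ to the center of $u$.

Every vertex assigned in this way shares its part and its center with a vertex that was assigned before the current partition was taken up. So each partition increases the largest distance from a vertex to its center by at most $\beta2^{i+2}$. After level $i$, this distance is at most $\xi\beta2^{i+3}$. The rule keeps each set $T(z,i)$ connected.

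It remains to show that every block $X$ of level $i$ gets assigned. Follow a shortest path in $G$ from a vertex $v\in X$ to $Z$, up to its first vertex $u$ outside $H_i$. Heights decrease along this path, so $u$ is already assigned, by induction on $i$. The vertex $u$ and all the blocks met before it lie in $\Ball(v,2^{i+2})$. One of the partitions has this ball inside a single part. With that partition, the rule assigns any of these blocks that are still unassigned, working back from $u$.
\end{proof}

\paragraph{Inside a block.} We subdivide each block recursively, down to singletons. Let $C$ be a connected set of diameter $\Delta>0$. Choose $y\in C$ to maximize the mass of $C^*=C\cap\Ball(y,\Delta/8)$. For $\theta\in[\Delta/8,\Delta/4)$, every edge of $G[C]$ that leaves $\Ball(y,\theta)$ has an end in $C\setminus C^*$. By averaging, we can choose $\theta$ so that these edges weigh at most $8\mu(C\setminus C^*)/\Delta$.

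The \emph{children} of $C$ are the components of $G[C\cap\Ball(y,\theta)]$, together with the sets that Lemma~\ref{lem:partition} gives for $C\setminus\Ball(y,\theta)$ and diameter $\Delta/2$. All children are connected and have diameter at most $\Delta/2$. The set $\cut(C)$ of edges of $E$ between different children satisfies
\begin{equation}\label{eq:cut}
\diam(C)\,w(\cut(C))=O\big(\mu(C)-\mu(C^*)\big).
\end{equation}

\begin{claim}\label{clm:chain}
Let $C_0$ be a block, and let $C_0,C_1,\dots$ be a sequence in which each set is a child of the previous one. Then $\sum_k\diam(C_k)\,w(\cut(C_k))=O(1)$.
\end{claim}

\begin{proof}
The set $C_{k+3}$ has diameter at most $\diam(C_k)/8$, so $\mu(C_{k+3})\le\mu(C_k^*)$. Give mass zero to the sets beyond the end of the sequence. By~\eqref{eq:cut}, the sum is $O\big(\sum_k(\mu(C_k)-\mu(C_{k+3}))\big)$. The inner sum telescopes to at most $3\mu(C_0)\le3$.
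\end{proof}

The \emph{clusters} are the singletons of $Z$, the sets $T(z,i)$, the blocks, and the descendants of blocks. They are connected, form a laminar family, and include every singleton. The \emph{parent} of a cluster is the smallest cluster that properly contains it, if there is one. Let $\cA_0$ be the family of clusters that contain a center. The maximal clusters outside $\cA_0$ are the blocks, and the parent of a block of level $i$ is some $T(z,i)$. For a cluster $X\notin\cA_0$, define
\[ \rho(X)=\diam(\text{parent of }X),\qquad \lambda(X)=\rho(X)\,w(\delta(X))/c_0, \]
where $c_0=c_0(h)$ is large enough for the next claim.

\begin{claim}\label{clm:refine}
The sum of $\lambda$ over all blocks is at most $M/2$. Further, let each of $\cX$ and $\cY$ be a family of pairwise disjoint clusters outside $\cA_0$, with every member of $\cY$ contained in a member of $\cX$. If some set of $k$ vertices meets the parent of every member of $\cY$, then
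\[ \lambda(\cY)\le\lambda(\cX)+k/2. \]
\end{claim}

\begin{proof}
The first statement follows from~\eqref{eq:blocks} and Claim~\ref{clm:assign}. For the second, $c_0\lambda(\cY)$ has a term $\rho(Y)w(uv)$ for each $Y\in\cY$ and each edge $uv$ with $u\in Y$ and $v\notin Y$. Let $X\in\cX$ contain $Y$. If $v\notin X$, we charge this term to the term $\rho(X)w(uv)$ of $c_0\lambda(\cX)$. That term is at least as large and is charged only once.

Otherwise, let $C$ be the smallest cluster containing $u$ and $v$. Then $C\subseteq X$, the edge $uv$ is in $\cut(C)$, and $C$ contains the parent of $Y$. So the term is at most $\diam(C)w(uv)$, and $C$ contains one of the $k$ vertices. Each edge gives at most two such terms. The clusters outside $\cA_0$ that contain a fixed vertex form a sequence as in Claim~\ref{clm:chain}. These terms therefore sum to $O(k)$.
\end{proof}

\subsection{Phase 2: Heavy clusters}

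An \emph{active family} is a family of clusters that contains $\cA_0$ and is closed under taking parents. Its members are \emph{active}, and its minimal members are its \emph{leaves}. It defines a partition of $V$ into \emph{pieces} of two kinds: the active singletons, called \emph{hubs}, and the maximal inactive clusters, called \emph{ordinary} pieces. The \emph{weight} $\omega(X)$ of a piece is $\lambda(X)$ if $X$ is ordinary and $0$ if $X$ is a hub. The \emph{anchor} of a piece is the smallest active cluster containing it. Thus a hub is its own anchor, and the anchor of an ordinary piece is its parent.

A set with one vertex from each leaf meets every anchor. Applying Claim~\ref{clm:refine} with $\cX$ the family of blocks gives:

\begin{observation}\label{obs:total}
The pieces of an active family with $N$ leaves have total weight at most $(M+N)/2$.
\end{observation}

Let $\cA_1$ be the smallest active family that contains the singletons of $B$, every cluster with more than $|U|/2$ vertices of $U$, and every cluster $X\notin\cA_0$ with $\lambda(X)>1$. We call clusters of the last kind \emph{heavy}.

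\begin{claim}\label{clm:heavy}
$\cA_1$ has at most $4M$ leaves, and its pieces have total weight at most $3M$.
\end{claim}

\begin{proof}
At most $2M$ leaves are singletons of $Z\cup B$. Since the leaves are disjoint, at most one contains more than half of $U$. The other leaves are heavy. If there are $k$ of them, Claim~\ref{clm:refine} gives $k\le M/2+k/2$, so $k\le M$. The bound on the weight follows from Observation~\ref{obs:total}.
\end{proof}

\begin{observation}\label{obs:ordinary}
In any active family containing $\cA_1$, an ordinary piece has weight at most $1$, contains no vertex of $B$, and contains at most half of $U$.
\end{observation}

\subsection{Phase 3: High-degree clusters}

Let $K=100\sigma$. Starting from $\cA_1$, we repeatedly activate an ordinary piece $Y$ of the current family that satisfies one of these conditions:
\begin{enumerate}
\item[(a)] The pieces of $\cA_1$ that touch $Y$ have total weight more than $K$.
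\item[(b)] $Y$ touches more than $K$ pairwise disjoint active clusters.
\end{enumerate}
The weights in (a) are those defined by $\cA_1$. To test (b), count the minimal clusters among the active clusters that touch $Y$. Let $\cA$ be the family at which the process stops. Leaves, pieces and anchors now refer to $\cA$ unless we say otherwise.

\begin{claim}\label{clm:territory}
$V$ can be partitioned into connected unions of pieces, called \emph{territories}, each containing exactly one leaf, with the following property. For every active cluster $C$, each vertex of $C$ is in the territory of a leaf contained in $C$.
\end{claim}

\begin{proof}
Start with each leaf as a territory, and process the other active clusters from the bottom up. When we reach $C$, its active children have been distributed among territories whose leaves are inside $C$. There is at least one such child, and the other children are pieces. Since $C$ is connected, we can add these pieces one at a time, each to the territory of an adjacent vertex of $C$ that has already been placed. All maximal clusters are active, so every vertex is placed.
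\end{proof}

\begin{claim}\label{clm:leaves}
$\cA$ has at most $6M$ leaves, and its pieces have total weight at most $4M$.
\end{claim}

\begin{proof}
Let $N$ be the number of leaves. Let $N_a$ and $N_b$ count those activated by (a) and by (b), so that $N\le4M+N_a+N_b$.

Each leaf activated by (a) lies inside a piece of $\cA_1$. Apply Lemma~\ref{lem:sparse} to these leaves, with unit weights, and to the pieces of $\cA_1$. We get $KN_a\le5\sigma(N_a+3M)$, so $N_a\le M$.

Each leaf activated by (b) touches more than $K$ disjoint members of $\cA$. By Claim~\ref{clm:territory}, it touches more than $K$ territories. It also lies inside a territory. Lemma~\ref{lem:sparse} with unit weights gives $KN_b\le5\sigma(N_b+N)$, so $N_b\le N/10$.

Hence $N\le6M$, and Observation~\ref{obs:total} bounds the weight.
\end{proof}

We can now measure the cost of removing a union of pieces $Q$. Let $\cN(Q)$ consist of the pieces inside $Q$ and the pieces that touch an \emph{ordinary} piece inside $Q$. Let $\kappa(Q)$ be the least size of a vertex set that meets the anchor of every member of $\cN(Q)$. By laminarity, this is the number of minimal sets among these anchors. Define
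\[ \price(Q)=\omega(\cN(Q))+\kappa(Q). \]
The price is monotone and subadditive. By Claim~\ref{clm:territory}, the anchor of a piece contains the leaf of that piece's territory. Therefore
\begin{equation}\label{eq:price}
\price(Q)\le(\text{weight of the pieces touching }Q)+(\text{number of territories touching }Q).
\end{equation}

\begin{claim}\label{clm:single}
Every piece has price at most $3K$.
\end{claim}

\begin{proof}
A hub has price $1$. Let $Y$ be ordinary. The minimal anchors of the members of $\cN(Y)$ are disjoint active clusters that touch $Y$. Since (b) fails, $\kappa(Y)\le K$. Each ordinary member of $\cN(Y)$ lies in an ordinary piece of $\cA_1$ that touches $Y$. Since (a) fails, those pieces of $\cA_1$ weigh at most $K$ in total. Claim~\ref{clm:refine} now gives $\omega(\cN(Y))\le K+K/2$.
\end{proof}

\subsection{Phase 4: Grouping pieces into cells}

We group the pieces in two steps. The first works inside territories, and ensures that Lemma~\ref{lem:sparse} applies to the groups formed in the second.

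\paragraph{Step 1.} Consider each territory in turn. While its unused part has a component of price more than $K$, grow a connected set in that component, one piece at a time, until its price first exceeds $K$. Call this set a \emph{core} and mark it used. By Claim~\ref{clm:single}, its price is at most $4K$. A territory in which no core is grown has price at most $K$, and we make the whole territory a core.

The components of the unused part of a territory are its \emph{atoms}. An atom is a union of pieces, has price at most $K$, and is adjacent to a core of the same territory. Attach each atom to one such core. A core together with its attached atoms is a \emph{star}. Every territory is a union of stars.

\paragraph{Step 2.} Now ignore the boundaries between territories. While the unused part of $V$ has a component of price more than $K$, grow a connected set in it, one atom at a time, until its price first exceeds $K$. Call this set a \emph{bunch} and mark it used. Its price is at most $2K$.

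\medskip
The \emph{cells} are the cores, the bunches, and the components of the part of $V$ that is still unused. They are connected, partition $V$, and have price at most $4K$ each.

\begin{claim}\label{clm:cells}
There are at most $7M$ cores and at most $M$ bunches.
\end{claim}

\begin{proof}
Suppose that $k$ cores have price more than $K$, and sum~\eqref{eq:price} over them. Give unit weights to cores and territories. A piece that meets a core is contained in it, and each core is contained in a territory. So Lemma~\ref{lem:sparse} applies to both terms, and
\[ Kk\le5\sigma(k+4M)+5\sigma(k+6M). \]
Thus $k\le M$. At most $6M$ further cores are whole territories.

Next suppose that there are $k'$ bunches. A bunch touches at least as many stars as territories. A star stays connected when any of its atoms are deleted, so Lemma~\ref{lem:sparse} applies with the stars as $\cX$ and the bunches as $\cY$. Summing~\eqref{eq:price} over the bunches gives
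\[ Kk'\le5\sigma(k'+4M)+5\sigma(k'+7M), \]
and so $k'\le M$.
\end{proof}

Contract every cell in $\Gamma$. In the resulting minor, the cores and bunches form a vertex cover of size at most $8m^2$. Apply Lemma~\ref{lem:separator} of Appendix~\ref{app:tools} twice, weighting each cell first by its number of vertices of $U$ and then by its number of vertices of $B$. The union of the two separators is a set $\cS$ of $O(m)$ cells. Each component of $\Gamma-\bigcup\cS$ contains at most half of $U$ and at most half of $B$.

\subsection{Phase 5: Constraints that cross the separator}

A \emph{separator piece} is a piece contained in a cell of $\cS$. The parts $V_1,\dots,V_r$ are the separator pieces and the components of $\Gamma-\bigcup\cS$. Every edge of $\Gamma$ between two parts has an end in a separator piece.

For each $Q\in\cS$, choose a set $P_Q$ of at most $4K$ vertices that meets the anchor of every $X\in\cN(Q)$. Let $\pi_Q(X)$ be a vertex of $P_Q$ in the anchor of $X$. If $X$ is a hub, $\pi_Q(X)$ is its only vertex. If $X$ is ordinary, all of $X$ is within distance $\rho(X)$ of $\pi_Q(X)$. The set $P$ has one variable for each location in $\bigcup_QP_Q$. We use the variable of $U\cup B$ at that location if there is one, and a new variable otherwise. Thus $|P|=O(m)$.

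For an ordinary piece $X$, let $F(X)$ be the set of edges of $F$ with exactly one end in $X$, and let $W(X)$ be their total weight. The path of each such edge meets $\delta(X)$, so
\begin{equation}\label{eq:W}
\rho(X)W(X)\le\rho(X)\,\tau w(\delta(X))=c_0\tau\,\omega(X).
\end{equation}
A constraint of $I$ is \emph{crossing} if it has an end in $U$, has no end in $P$, and has its ends in different parts. We obtain $I'$ in three steps. Throughout, $F$ and $F(X)$ refer to $I$.

\paragraph{Step 1: Ties.} Consider each $Q\in\cS$, each ordinary $X\in\cN(Q)$, and each $ab\in F(X)$ with $a\in X$. Unless $a=\pi_Q(X)$, add a positive edge between $a$ and $\pi_Q(X)$ with the same weight as $ab$. We call it a \emph{tie} of $ab$.

\paragraph{Step 2: Demands.} Let $st$ be a crossing demand, and let $X\ni s$ and $X'\ni t$ be the pieces of its ends. They are distinct, and one of them lies in a cell $Q\in\cS$. Every hub of $\cN(Q)$ is a portal, while $s$ and $t$ are not portals. So the piece that lies in $Q$ is ordinary. The other piece is therefore in $\cN(Q)$, and it is ordinary too. Name the two pieces so that $\rho(X)\ge\rho(X')$. Delete the demand and record the triple $(Q,X,\pi_Q(X'))$.

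After all crossing demands have been treated, consider each distinct recorded triple $(Q,X,p)$. Add one negative edge of weight $W(X)$ between $\pi_Q(X)$ and $p$, and call it a \emph{guard} of $X$. A guard may be a loop, in which case every labeling pays for it.

\paragraph{Step 3: Positive edges.} Let $ab\in F$ be crossing. Its path has an edge between two parts. That edge is in $\delta(X)$ for some separator piece $X$, which lies in some $Q\in\cS$. Replace $ab$ by two positive edges of the same weight, one from $a$ to $\pi_Q(X)$ and one from $\pi_Q(X)$ to $b$.

\begin{claim}\label{clm:dominate}
$I'$ dominates $I$.
\end{claim}

\begin{proof}
Let $\varphi$ be a feasible labeling of $I'$. Say that a variable $a\in U$ in an ordinary piece $X$ is \emph{detached} in either of two cases: $\varphi$ pays for a guard of $X$, or $\varphi(a)\ne\varphi(\pi_Q(X))$ for some $Q\in\cS$ with $X\in\cN(Q)$. Give each detached variable the new label $\psi(a)=(\varphi(a),X)$, and put $\psi=\varphi$ on the other variables of $I$. Any two variables separated by $\varphi$ are also separated by $\psi$. Hence $\psi$ satisfies the demands that were kept, and pays no more than $\varphi$ for the negative edges of $I$.

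Consider a deleted demand $st$, with $Q$, $X$ and $X'$ as in Step~2. If $s$ or $t$ is detached, then $\psi(s)\ne\psi(t)$, because $X\ne X'$. Otherwise $\varphi$ pays for no guard of $X$, and
\[ \psi(s)=\varphi(\pi_Q(X))\ne\varphi(\pi_Q(X'))=\psi(t). \]
So $\psi$ is feasible.

Now let $ab$ be a positive edge of $I$ for which $\psi$ pays. If $\varphi(a)\ne\varphi(b)$, then $\varphi$ pays for $ab$ or for one of the two edges that replaced it. Otherwise one end, say $a$, is detached. Let $X$ be its piece. We have $b\in U\cup B$. If $b$ were in $X$, it would be in $U$ by Observation~\ref{obs:ordinary}. It would then be detached as well, with the same new label as $a$. So $ab\in F(X)$. Since $a$ is detached, $\varphi$ pays for a tie of $ab$ or for a guard of $X$. A tie covers the weight of $ab$ and is charged for no other edge. A guard covers the weight of all of $F(X)$. Thus $\psi$ costs no more than $\varphi$.
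\end{proof}

\begin{claim}\label{clm:volume}
The volume of $I'$ exceeds that of $I$ by $O(m\tau)=O(\vol(U)/m)$.
\end{claim}

\begin{proof}
Fix $Q\in\cS$ and an ordinary $X\in\cN(Q)$. The ties added for this pair have volume at most $\rho(X)W(X)$. The pair has at most $|P_Q|\le4K$ guards. Each has weight $W(X)$. The demand that gave rise to a guard shows that its length is at most $\rho(X)+\rho(X')\le2\rho(X)$.

The edges rerouted through $\pi_Q(X)$ in Step~3 on account of $X$ have total weight at most $\tau w(\delta(X))$. The shortest path of each contains a vertex of $X$, so its length grows by at most $2\rho(X)$. Rerouting through a hub adds no length.

By~\eqref{eq:W}, the pair $(Q,X)$ adds volume $O(\tau\,\omega(X))$. Finally, $\omega(\cN(Q))\le4K$ and $|\cS|=O(m)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Every phase takes polynomial time. No demand is added, so $I'$ is a surrogate by Claim~\ref{clm:dominate}. All crossing constraints have been removed, every added edge has an end in $P$, and every guard has both ends in $P$. This proves S1. For S2, the parts that are components are balanced by the choice of $\cS$. The ordinary separator pieces are balanced by Observation~\ref{obs:ordinary}, and the remaining parts are single portals. Claim~\ref{clm:volume} proves S3.
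\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $m=\lceil2\gamma(\log_2n+1)/\epsilon\rceil$. Start with the region $(V,\emptyset)$ of $I_0$, apply Lemma~\ref{lem:split}, and recurse on each $(U_j,B_j)$ with $U_j\ne\emptyset$. By S2, we always have $|B|\le2\gamma m\le m^2$, and the recursion has at most $\log_2n+1$ levels.

The regions of one level have disjoint sets $U$, and no constraint joins two of these sets. A variable that has been a portal is in none of them. So splitting one region does not affect the others, and their volumes sum to at most the volume of the current system. By S3, each level multiplies the volume by at most $1+\gamma/m$. The initial volume is at most $\sum_ec(e)x(e)$, and it grows in total by a factor of at most $e^{\epsilon/2}\le1+\epsilon$.

Give each node of the recursion tree the bag $B\cup P$, which has at most $3\gamma m$ variables. Every variable first becomes a portal at a unique node. It occurs in any other bag only as a member of $B$, and then it is also in the parent bag. So its bags form a subtree. For a constraint of the final system, consider the last node at which it was created or had an end in $U$. Its ends lie in $U\cup B\cup P$ and in no $U_j$, so both are in that node's bag. We thus have a tree decomposition of width $O(\epsilon^{-1}\log n)$.

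There are $O(n\log n)$ nodes. After each split we merge parallel edges of the same sign by adding their weights, which keeps the system of polynomial size. Every weight is a non-negative integer combination of the input weights, and each level multiplies the total weight by $O(m)$. This bounds the bit lengths independently of $x$.
\end{proof}

\appendix

\section{Notation and definitions}\label{app:notation}

A \emph{minor} of a graph is obtained from a subgraph by contracting disjoint connected sets. A graph is \emph{$K_h$-minor-free} if the complete graph on $h$ vertices is not one of its minors. We assume $h\ge4$, which loses no generality. By repeatedly removing a vertex of degree at most $\sigma$, we can color a simple $K_h$-minor-free graph properly with $\sigma+1$ colors, and orient it with out-degrees at most $\sigma$.

A \emph{tree decomposition} of a graph is a tree whose nodes carry vertex sets, called \emph{bags}. The two ends of each edge must share a bag, and the bags containing any one vertex must form a nonempty subtree. The \emph{width} is the largest size of a bag, minus one. The \emph{constraint graph} of a system has the variables as vertices and the constraints as edges. A family of sets is \emph{laminar} if any two of its members are disjoint or nested. Weights, loads and masses extend to sets and families by summation.

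\section{Covers, partitions and separators}\label{app:tools}

We use the following result of Krauthgamer, Lee, Mendel and Naor~\cite{KLMN04}. It is obtained by enumerating the choices in the decomposition of Klein, Plotkin and Rao~\cite{KPR93}, and the construction is deterministic.

\begin{theorem}[\cite{KPR93,KLMN04}]\label{thm:cover}
There are constants $\xi$ and $\beta$, depending only on $h$, with the following property. Given a connected $K_h$-minor-free graph with positive edge lengths and a radius $r>0$, one can compute in polynomial time $\xi$ partitions of its vertices into parts of diameter at most $\beta r$, such that every ball of radius $r$ is contained in a part of at least one partition.
\end{theorem}

Filtser~\cite{Filtser24} achieves $\xi=O(h^2)$ and $\beta=O(h)$, with absolute constants, in expected polynomial time. All our constants are polynomial in $h$, $\xi$ and $\beta$. With these covers our algorithm therefore runs in expected time $n^{\mathrm{poly}(h)/\epsilon}$.

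The next lemma is the standard low-diameter partition of~\cite{KPR93}. We derive the form that we need.

\begin{lemma}\label{lem:partition}
Let $w$ and $\mu$ be as in Section~\ref{sec:split}. Given $H\subseteq V$ and $\Delta>0$, we can partition $H$ in polynomial time into sets that are connected in $G$ and have diameter at most $\Delta$, so that the edges of $E$ between different sets have total $w$-weight at most $\xi\beta\mu(H)/\Delta$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:cover} to $G$ with $r=\Delta/\beta$. For the $j$th partition, let $g_j(v)$ be the minimum of $2r$ and the distance from $v$ to the complement of its part. Given a threshold $\theta_j\in(0,r)$, delete an edge $uv$ of $G[H]$ in two cases: exactly one of $g_j(u)$ and $g_j(v)$ exceeds $\theta_j$, or both do and $u,v$ lie in different parts.

If $u$ and $v$ share a part, then $|g_j(u)-g_j(v)|\le x(uv)$. If they do not, both values are at most $x(uv)$. So a uniformly random threshold deletes $uv$ with probability at most $x(uv)/r$. There are $O(n)$ essentially different thresholds, and the best one deletes weight at most $\mu(H)/r$.

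Do this for every $j$, and return the components that remain. For each $v\in H$ there is a $j$ with $g_j(v)>r$. The whole component of $v$ then has $g_j>\theta_j$ and lies in a single part of the $j$th partition. Its diameter is therefore at most $\Delta$.
\end{proof}

Alon, Seymour and Thomas~\cite{AST90} show how to find, in polynomial time, at most $h^{3/2}\sqrt{k}$ vertices in a $k$-vertex $K_h$-minor-free graph whose deletion leaves components with at most $2k/3$ vertices. Applied recursively, this gives a tree decomposition of width $O(\sqrt k)$. We need a standard extension to graphs with a small vertex cover.

\begin{lemma}\label{lem:separator}
Let $J$ be a $K_h$-minor-free graph with non-negative vertex weights and a given vertex cover $C$ of size $k\ge1$. In polynomial time we can find $O(\sqrt k)$ vertices whose deletion leaves components that each have at most half of the total weight.
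\end{lemma}

\begin{proof}
Scan the vertices outside $C$. If the current vertex has a pair of neighbors that is not yet reserved, let it reserve one such pair. The reserved pairs are the edges of a simple minor of $J$ on $C$, so at most $\sigma k$ vertices reserve a pair. These vertices and $C$ induce a subgraph with $O(k)$ vertices. Take a tree decomposition of this subgraph of width $O(\sqrt k)$.

Add to each bag the pairs reserved by its vertices. This at most triples the size of a bag. The result is still a tree decomposition, because a reserving vertex already shared a bag with each member of its pair.

Let $v$ be a vertex that is not yet in the decomposition. Every pair of its neighbors is reserved, and so shares a bag. By the Helly property for subtrees, some bag contains all the neighbors of $v$. Attach to that bag a new bag consisting of $v$ and its neighbors. This gives a tree decomposition of $J$ of width $O(\sqrt k)$. Place the weight of each vertex on one node whose bag contains it. The bag of a weighted centroid of the tree is the required set.
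\end{proof}

\section{Reduction to multicut}\label{app:reduction}

The following reduction is due to Demaine, Emanuel, Fiat and Immorlica~\cite{DEFI06}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Discard the edges of weight zero and merge parallel edges of the same sign. Keep the positive edges as supply edges. For each negative edge $e=uv$, add a vertex $y_e$, a supply edge $uy_e$ with the weight of $e$, and a demand $y_ev$. The supply and demand edges together form a subdivision of the input graph. This graph has $O(n)$ vertices and, since $h\ge4$, is $K_h$-minor-free.

A clustering extends to a feasible labeling of the same cost. Give $y_e$ the label of $u$ if $u$ and $v$ are in different groups, and a label of its own otherwise. Conversely, a feasible labeling restricts to a clustering of no greater cost. Indeed, if $u$ and $v$ have the same label, then $y_e$ has a different one, so the labeling pays for $uy_e$.

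If the supply graph is disconnected, we solve its components separately and use disjoint sets of labels for them. This satisfies every demand between components at no cost. Theorem~\ref{thm:multicut} now gives the result.
\end{proof}

\end{document}
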